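# OPTIMAL SPARSIFIERS FOR ROBUST REGRESSION BY LOCAL LINEAR APPROXIMATION

Claude

*Autonomous unpublished manuscript*

Jambulapati, Lee, Liu and Sidford show that many regression objectives with $n$ terms and $d$ coefficients can be approximated by a reweighted sum of nearly $d$ terms. Their bound carries several logarithmic factors, and it covers Tukey's bounded loss only when the data and the coefficients are restricted. We determine the optimal number of terms. Every data set has a reweighting with $O(d\varepsilon^{-2}\log(2+n\varepsilon^2/d))$ nonzero weights that has relative error $\varepsilon$ simultaneously for all coefficient vectors and all losses that are concave nondecreasing functions of the squared residual. For the Huber, Tukey and other standard robust losses we prove a matching lower bound when $d^{-1/2}\le\varepsilon\le1/20$ and $n\ge d/\varepsilon^2$. The weights come from the local linear approximation (LLA) of a randomized logarithm penalty, one step of which sets half of them exactly to zero. We also give a polynomial-time construction whose size is larger by the cube of a logarithm.

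**1. Introduction.** Robust regression minimizes $\sum_{i=1}^n\rho(\mathbf x_i^{\mathsf T}\boldsymbol\beta)$ for a loss $\rho$ that grows more slowly than the square. Here the response is absorbed into $\mathbf x_i\in\mathbb R^d$ as one coordinate. When $n$ is much larger than $d$, one would like to keep a few observations and reweight them so that the objective changes by a factor $1\pm\varepsilon$ at most, for every $\boldsymbol\beta$. Such a reweighting is called a sparsifier, or coreset.

For power losses $|t|^p$ with $p\le2$, the size is now well understood. Batson, Spielman and Srivastava [3] obtained $O(d/\varepsilon^2)$ terms for $p=2$. Reis and Rothvoss [16] proved the same for $p=1$, removing a logarithm from the theorem of Talagrand [18]. Linear bounds for other powers are due to Dai and Kosov [8]; see also [21].

The losses used in robust statistics are not homogeneous, and less is known about them. For the Huber loss, Musco, Musco, Woodruff and Yasuda [14] obtained a bound of order $d^{4-2\sqrt2}$ in the dimension, up to logarithms. Jambulapati, Lee, Liu and Sidford [11] improved it to

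$$O\big(d\varepsilon^{-2}\log n\,\log^3(d\varepsilon^{-1}\log n)\big).\tag{1.1}$$

Bounded losses are harder. For the Tukey loss $\min(t^2,1)$, whose sparsification was studied by Clarkson, Wang and Woodruff [7], the bound of [11] is $d^{1+o(1)}\varepsilon^{-2}$ up to logarithms. It requires polynomial bounds on the data and on $\boldsymbol\beta$. Without these restrictions we know of no earlier bound that is subquadratic in $d$. Two questions remain. Does the Tukey loss always have a sparsifier of nearly linear size? What is the correct order of the size for the Huber and Tukey losses?

We answer both questions with the LLA of Zou and Li [20]. They replace a concave penalty by its tangent at an initial estimate, and show that the resulting weighted $L_1$ problem gives a sparse solution in a single step. We apply this idea to the weights of the observations instead of the regression coefficients. Put

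$$N(d,n,\varepsilon)=\frac d{\varepsilon^2}\log\Big(2+\frac{n\varepsilon^2}d\Big).\tag{1.2}$$

We obtain three results. First, repeated LLA steps give a sparsifier of size $O(N)$, with no condition on the data or the coefficients. The same weights serve all the usual robust losses and all their tuning constants. Second, the order $N$ is necessary even for the Huber loss alone, or the Tukey loss alone. In particular, the linear bounds for powers do not extend to these losses. Third, size $O(N\log^3(2+N))$ is attainable in polynomial time. This extends (1.1) to bounded losses.

Section 2 describes the LLA step and its sparsity. Section 3 states the upper and lower bounds, Section 4 gives the polynomial-time method, and Section 5 contains examples. All proofs are collected in Section 6.

**2. Local linear approximation for the weights.** The data $\mathbf x_1,\dots,\mathbf x_n\in\mathbb R^d$ are arbitrary and nonrandom. Zero vectors contribute nothing and are discarded by our constructions. The letters $C,C_0,C_1,\dots$ denote absolute constants, all at least 1, and $C$ may change from line to line.

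2.1. *Robust loss functions.* Let $\Phi$ be the class of concave nondecreasing functions $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$. For weights $\mathbf w\ge0$ and a positive semidefinite $d\times d$ matrix $\mathbf A$, define

$$L_{\mathbf w}(\varphi,\mathbf A)=\sum_iw_i\,\varphi(\mathbf x_i^{\mathsf T}\mathbf A\mathbf x_i).$$

The choice $\mathbf A=\boldsymbol\beta\boldsymbol\beta^{\mathsf T}$ gives regression with the loss $\rho(t)=\varphi(t^2)$. We call $\mathbf v\ge0$ a *universal $\varepsilon$-sparsifier* of $\mathbf w$ if

$$|L_{\mathbf v}(\varphi,\mathbf A)-L_{\mathbf w}(\varphi,\mathbf A)|\le\varepsilon L_{\mathbf w}(\varphi,\mathbf A)\qquad\text{for all }\varphi\in\Phi\text{ and }\mathbf A\succeq0.\tag{2.1}$$

Its *size* is its number of nonzero entries.

Write $T(u)=\min(u,1)$. The following reduction is standard; Goel and Estrin [10] use it for concave costs in networks.

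PROPOSITION 1. *If (2.1) holds for $\varphi=T$ and all $\mathbf A\succeq0$, then it holds for all $\varphi\in\Phi$. The same is true when $\mathbf A$ is restricted throughout to the form $\boldsymbol\beta\boldsymbol\beta^{\mathsf T}$.*

2.2. *Importance sampling.* The method of [11] samples observations independently, with probabilities that combine importance scores from many scales. It has two limitations for our purpose. Its analysis needs a polynomial lower bound on the growth of the loss, which $T$ violates. Moreover, sampling with replacement needs order $d\log d$ draws just to see each of $d$ orthogonal directions. We therefore choose the weights by optimization.

2.3. *Local linear approximation.* Consider $m$ nonzero observations with positive weights $\mathbf w$. Let $\mathcal C_\delta(\mathbf w)$ be the set of their universal $\delta$-sparsifiers. It is closed and convex. It is also bounded, as one sees by taking $\varphi=T$ and $\mathbf A$ a large multiple of the identity.

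To find a sparse point $\mathbf v$ of this set, we use the logarithm penalty $\sum_i\sigma_i\log v_i$, where the $\sigma_i$ are independent and uniform on $[0,1]$. The tangent bound $\log v_i\le\log w_i+(v_i-w_i)/w_i$ leads to the one-step weights

$$\mathbf w^{(1)}\in\arg\min\Big\{\sum_{i=1}^m\frac{\sigma_i}{w_i}\,v_i:\ \mathbf v\in\mathcal C_\delta(\mathbf w)\Big\}.\tag{2.2}$$

This is the analogue of the one-step logarithm estimator of Zou and Li [20], and of the reweighting of Candès, Wakin and Boyd [6]. The random factors break symmetry. Eldan and Singh [9] used random linear objectives in a similar way in discrepancy theory.

THEOREM 1. *Suppose that $\lambda\le w_i\le2\lambda$ for $i=1,\dots,m$ and some $\lambda>0$. If $\delta\ge C_0\sqrt{d/m}$, then with probability at least $1-2^{-m}$ every solution of (2.2) has at most $m/2$ nonzero entries.*

On the support of a solution, the optimality conditions express $\boldsymbol\sigma$ as a difference of two mixtures of loss vectors. The next theorem shows that such mixtures occupy too little volume for this to happen on many coordinates. For a bounded set $\mathcal F\subset\mathbb R^k$, let $\gamma(\mathcal F)=E\sup_{\mathbf f\in\mathcal F}\langle\mathbf g,\mathbf f\rangle$ be its Gaussian width, where $\mathbf g$ is standard normal.

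THEOREM 2. *Given $\mathbf x_1,\dots,\mathbf x_k\in\mathbb R^d$, let $\mathcal Y$ be the set of all $\mathbf y\in[0,1]^k$ of the form*

$$y_i=\sum_jc_j\,T(\mathbf x_i^{\mathsf T}\mathbf A_j\mathbf x_i),\qquad c_j\ge0,\quad\mathbf A_j\succeq0,$$

*with any finite number of terms. Then $\gamma(\mathcal Y)\le C_1\sqrt{dk}$.*

This is the main technical result. The difficulty is that $\sum_jc_j$ is unrestricted. We begin by writing the exponential of a concave function as a Laplace transform, a device that also links LLA to the EM algorithm in [20]. Like the SCAD penalty considered there, $T$ is flat on a half-line and has no such representation. We treat its smooth part with complex arguments of the transform, and its corner by isolating one point of a Poisson process. Brakensiek and Guruswami [5] use closure under unions in a related way to sparsify codes.

**3. Sparsifiers of optimal size.**

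3.1. *Upper bound.* Theorem 1 requires comparable weights, and the step (2.2) need not keep them comparable. We therefore group the weights dyadically before each step. The number of relevant groups accounts for the logarithm in (1.2). Shrinking the support repeatedly, with geometrically increasing errors, follows Reis and Rothvoss [16] and Basu, Kothari, Meka and Tudose [2].

THEOREM 3. *Let $0<\varepsilon\le1$, and let the initial weights satisfy $w_i^{(0)}\ge1$ and $\sum_iw_i^{(0)}=W$. Then $\mathbf w^{(0)}$ has a universal $\varepsilon$-sparsifier of size at most $C_2N(d,W,\varepsilon)$. For unweighted data, the size is at most*

$$C_2\frac d{\varepsilon^2}\log\Big(2+\frac{n\varepsilon^2}d\Big).$$

3.2. *Lower bound.* Fix a single even loss $\rho\ge0$. We assume that it grows at different rates near zero and near infinity:

(A). $\rho(1)>0$, and $\rho(t)\le K\min(|t|^a,|t|^b)$ for all $t$, with some $K>0$ and $a>b\ge0$.

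THEOREM 4. *Under (A), there is $c_\rho>0$ with the following property. If $d^{-1/2}\le\varepsilon\le1/20$ and $n\ge d/\varepsilon^2$, then there are $\mathbf x_1,\dots,\mathbf x_n\in\mathbb R^d$ such that every $\mathbf w\ge0$ satisfying*

$$\Big|\sum_i(w_i-1)\rho(\mathbf x_i^{\mathsf T}\boldsymbol\beta)\Big|\le\varepsilon\sum_i\rho(\mathbf x_i^{\mathsf T}\boldsymbol\beta)\qquad\text{for all }\boldsymbol\beta\in\mathbb R^d\tag{3.1}$$

*has at least $c_\rho N(d,n,\varepsilon)$ nonzero entries.*

In this range, the worst-case size is therefore of exact order $N(d,n,\varepsilon)$ for every loss $\varphi(t^2)$, $\varphi\in\Phi$, that satisfies (A). Serving all of $\Phi$ costs only a constant factor more than serving one such loss.

**4. Implementation.** Problem (2.2) has infinitely many constraints, and we do not know how to solve it in polynomial time. For regression it can be replaced by a cheaper step. The step protects several disjoint spanning subsets and samples the other observations, as Koutis and Xu [12] do for graphs. Protecting important rows before halving also appears in [7].

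A *spanner* of a list of vectors is a sublist such that every vector in the list is a combination of the sublist with coefficient vector of Euclidean norm at most 1. The local search of Bhaskara, Mahabadi and Vakilian [4] finds a spanner of size at most $3d$. We recall it in Section 6.6.

ALGORITHM 1. Let $N=N(d,n,\varepsilon)$, and start with unit weights. While the number $M$ of nonzero weights exceeds $C_3N\log^3(2+N)$, perform the following round.

Step 1. Group the observations by their current weight, which is a power of 2. Select the groups with at least $M/\{4\log_2(32n/M)\}$ members.

Step 2. In each selected group, of size $m$ say, set aside a spanner of the group, then a spanner of what remains, and so on, $\lfloor m/(6d)\rfloor$ times. Let $U$ be the final remainder.

Step 3. For each such $U$, draw independent uniform signs $\xi_i$, $i\in U$. Reverse all of them if fewer than half are negative. Multiply $w_i$ by $1+\xi_i$.

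THEOREM 5. *For rational data and $0<\varepsilon\le1$, Algorithm 1 runs in polynomial time and returns at most $C_3N\log^3(2+N)$ nonzero weights, provided that a run in which no group is selected is stopped and counted as a failure. With probability at least $0.99$ it does not fail, and its output satisfies (3.1) simultaneously for all $\rho(t)=\varphi(t^2)$, $\varphi\in\Phi$.*

**5. Examples.**

EXAMPLE 1 (*M-estimation*). Let $\rho$ be an even, locally absolutely continuous loss with $\rho(0)=0$. It has the form $\varphi(t^2)$, $\varphi\in\Phi$, whenever $\rho'(t)/t$ is nonnegative and nonincreasing on $(0,\infty)$. This covers the following losses, each of which also satisfies (A).

| Loss | $\rho(t)$ | $(a,b)$ |
|---|---|---|
| Huber | $\int_0^{\lvert t\rvert}\min(s,1)\,ds$ | $(2,1)$ |
| Tukey, truncated square | $\min(t^2,1)$ | $(2,0)$ |
| Tukey biweight | $1-(1-t^2)_+^3$ | $(2,0)$ |
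| Cauchy | $\log(1+t^2)$ | $(2,1)$ |
| Welsch | $1-e^{-t^2}$ | $(2,0)$ |

Theorems 3 and 4 give the optimal order for all five. The class $\Phi$ is closed under rescaling, so the tuning constant may be chosen after the data have been reduced.

EXAMPLE 2 (*Penalized fitting*). Add any nonnegative penalty on $\boldsymbol\beta$, such as LASSO or SCAD. For $\varepsilon<1$, a global minimizer of the reduced problem is within a factor $(1+\varepsilon)/(1-\varepsilon)$ of optimal for the full problem. One sparsifier serves the whole regularization path.

EXAMPLE 3 (*Multivariate problems*). If $\mathbf A$ is the projection onto the orthogonal complement of a subspace $V$, then $L_{\mathbf w}(\varphi,\mathbf A)=\sum_iw_i\varphi(\operatorname{dist}(\mathbf x_i,V)^2)$. Theorem 3 thus covers robust subspace fitting in all dimensions at once. Appending a constant coordinate gives the sums $\sum_iw_i\varphi\{(\mathbf x_i-\boldsymbol\mu)^{\mathsf T}\boldsymbol\Sigma^{-1}(\mathbf x_i-\boldsymbol\mu)\}$ used to estimate location and scatter.

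**6. Proofs.** We allow the coordinates in the definition of $\gamma$ to lie in a Euclidean space, and identify $\mathbb C$ with $\mathbb R^2$. We use four standard facts.

(G1). Taking the closed convex hull does not change $\gamma$. The width of a class of sums, or of tuples, is at most the sum of the widths of the component classes. The same holds for integrals.

(G2). Applying a $K$-Lipschitz map to each coordinate multiplies the width by at most $K$. The maps may depend on the coordinate, and need only be Lipschitz on the values attained. This follows from the Sudakov–Fernique inequality ([19], Chapter 7).

(G3). A subset of $\{0,1\}^k$ with VC dimension at most $V$ has width at most $C\sqrt{Vk}$ ([19], Chapter 8).

(G4). A compact convex set $\mathcal F\subset\mathbb R^k$ satisfies $\operatorname{vol}(\mathcal F)^{1/k}\le6\gamma(\mathcal F)/k$. This follows from Urysohn's inequality ([15], Chapter 1).

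6.1. *Proof of Proposition 1.* Fix $\mathbf A$, and let $0=t_0<t_1<\dots<t_q$ list 0 and the distinct values of $\mathbf x_i^{\mathsf T}\mathbf A\mathbf x_i$. Let $b_j$ be the slope of the chord of $\varphi$ over $[t_{j-1},t_j]$, and put $b_{q+1}=0$. These slopes are nonincreasing. At each of the listed points,

$$\varphi(u)=\sum_{j=1}^q(b_j-b_{j+1})\,t_j\,T(u/t_j).$$

Hence $L_{\mathbf w}(\varphi,\mathbf A)$ is a nonnegative combination of the numbers $L_{\mathbf w}(T,\mathbf A/t_j)$, with coefficients that do not depend on $\mathbf w$. Both claims follow. $\square$

6.2. *Proof of Theorem 1.* We use Theorem 2, which is proved independently in Section 6.3. Let $\mathcal B$ be the closed convex hull of the probability vectors

$$\big(w_iT(\mathbf x_i^{\mathsf T}\mathbf A\mathbf x_i)/L_{\mathbf w}(T,\mathbf A)\big)_{i\le m},\qquad\mathbf A\succeq0,\quad L_{\mathbf w}(T,\mathbf A)>0,$$

and let $h$ be its support function. Write $v_i=w_i(1+s_i)$. By Proposition 1, problem (2.2) minimizes $\langle\boldsymbol\sigma,\mathbf s\rangle$ subject to $h(\mathbf s)\le\delta$, $h(-\mathbf s)\le\delta$ and $s_i\ge-1$.

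The point $\mathbf s=0$ is strictly feasible, so the KKT conditions hold at any solution $\mathbf s$. Thus there are $\alpha,\alpha'\ge0$, vectors $\mathbf y,\mathbf y'\in\mathcal B$ and $\boldsymbol\eta\ge0$ with

$$\boldsymbol\sigma+\alpha\mathbf y-\alpha'\mathbf y'-\boldsymbol\eta=0,\tag{6.1}$$

$$\alpha\langle\mathbf y,\mathbf s\rangle=\alpha\delta,\qquad-\alpha'\langle\mathbf y',\mathbf s\rangle=\alpha'\delta,\qquad\eta_i(1+s_i)=0.$$

Taking the inner product of (6.1) with $\mathbf s$ gives

$$(\alpha+\alpha')\delta+\sum_i\eta_i=-\langle\boldsymbol\sigma,\mathbf s\rangle\le m.$$

Put $\mathbf z=\alpha\delta\mathbf y/4$ and $\mathbf z'=\alpha'\delta\mathbf y'/4$. Then $\sum_i(z_i+z_i')\le m/4$, so $z_i+z_i'>1$ for at most $m/4$ indices.

Suppose that $\mathbf v$ has more than $m/2$ nonzero entries. Since $\eta_i=0$ at those entries, there is a set $S$ of size $k\ge m/4$ on which

$$\sigma_i=(4/\delta)(z_i'-z_i),\qquad0\le z_i,z_i'\le1.$$

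Let $\overline{\mathcal Y}_S$ be the closure of the set in Theorem 2 for the observations in $S$. Since $\lambda/w_i\le1$, the vector $(\lambda z_i/w_i)_{i\in S}$ lies in $[0,1]^S$. It is also a limit of nonnegative combinations of the kind in Theorem 2. Rescaling these combinations by factors tending to 1 shows that it belongs to $\overline{\mathcal Y}_S$. The same applies to $\mathbf z'$. Therefore

$$\boldsymbol\sigma_S\in\mathcal F_S:=(4/\delta)\operatorname{diag}(w_i/\lambda)_{i\in S}\,(\overline{\mathcal Y}_S-\overline{\mathcal Y}_S).$$

For fixed $S$, the set $\mathcal F_S$ is nonrandom, compact and convex. Theorem 2 and (G1)–(G2) give $\gamma(\mathcal F_S)\le16C_1\sqrt{dk}/\delta$. With $C_0=2^{16}C_1$, (G4) yields

$$P(\boldsymbol\sigma_S\in\mathcal F_S)\le\operatorname{vol}(\mathcal F_S)\le\Big(\frac{96C_1}\delta\sqrt{\frac dk}\Big)^k\le\Big(\frac{192C_1}{C_0}\Big)^k\le2^{-8k}\le2^{-2m}.$$

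A union bound over at most $2^m$ sets $S$ proves the theorem. $\square$

6.3. *Proof of Theorem 2.* Put $D=\sqrt{dk}$ and

$$\mathcal K=\{(\mathbf x_i^{\mathsf T}\mathbf A\mathbf x_i)_{i\le k}:\mathbf A\succeq0\}.$$

This set contains 0 and is closed under addition. Let $\mathcal M$ be the set of finite nonnegative measures on $\mathcal K$ with finite support. For $\mu\in\mathcal M$ and a function $f$ on $[0,\infty)$, define the vector $\mu[f]$ by

$$\mu[f]_i=\int f(u_i)\,\mu(d\mathbf u).$$

Then $\mathcal Y=\{\mu[T]:\mu\in\mathcal M\}\cap[0,1]^k$. Functions and products of vectors are taken coordinatewise below.

*Step 1: quadratic forms.* Let $\mathbf u\in\mathcal K$ correspond to $\mathbf A$. For independent $\mathbf Z\sim\mathcal N(0,\mathbf A)$ and $Z_0\sim\mathcal N(0,1)$,

$$p_i:=P(\mathbf x_i^{\mathsf T}\mathbf Z>|Z_0|)=\pi^{-1}\arctan\sqrt{u_i}.$$

The vector $\mathbf p$ is an average of indicator vectors of half-spaces, a class of VC dimension at most $d+1$. The map $p\mapsto\exp\{-\tan^2(\pi p)\}$ is Lipschitz on $[0,1/2)$. Hence (G1)–(G3) give

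$$\gamma\{e^{-\mathbf u}:\mathbf u\in\mathcal K\}\le CD.\tag{6.2}$$

*Step 2: Laplace transforms.* For complex $z$ with $\operatorname{Re}z=1$, let $e_z(u)=1-e^{-zu}$. Let $\Pi\in\mathcal M$ be a Poisson process with intensity $\mu$. That is, each atom $\mathbf u$ of $\mu$ receives an independent Poisson multiplicity with mean $\mu(\{\mathbf u\})$. The sum $\bar{\mathbf u}$ of the points of $\Pi$ lies in $\mathcal K$, and the Poisson generating function gives

$$\exp(-\mu[e_z])=E\,e^{-z\bar{\mathbf u}}.$$

The map $t\mapsto t^z$ is $|z|$-Lipschitz on $(0,1]$. By (6.2), (G1) and (G2),

$$\gamma\{\exp(-\mu[e_z]):\mu\in\mathcal M\}\le C|z|D.\tag{6.3}$$

*Step 3: smooth functions.* Define the cutoff vector

$$\zeta(\mu)=\min\{1,(3-\mu[e_1])_+\}.$$

It is a Lipschitz function of $\exp(-\mu[e_1])$, so

$$\gamma\{\zeta(\mu):\mu\in\mathcal M\}\le CD.\tag{6.4}$$

Since $e_z(u)=z\int_0^ue^{-zs}\,ds$, we have $|e_z|\le|z|e_1$. Thus $|\mu[e_z]_i|/(6|z|)\le1/2$ whenever $\zeta(\mu)_i>0$.

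Fix a bounded Lipschitz function $\ell:\mathbb C\to\mathbb C$ with $\ell(e^{-s})=s$ for $|s|\le1/2$. One is obtained by multiplying the negative principal logarithm by a smooth cutoff. Then, for every $\mu\in\mathcal M$,

$$\zeta(\mu)\,\mu[e_z]=6|z|\,\zeta(\mu)\,\ell\Big(\exp\Big\{-\frac{\mu[e_z]}{6|z|}\Big\}\Big).$$

A product of bounded Lipschitz functions is Lipschitz, and $\mu/(6|z|)\in\mathcal M$. So (6.3) and (6.4) imply

$$\gamma\{\zeta(\mu)\mu[e_z]:\mu\in\mathcal M\}\le C|z|^2D.\tag{6.5}$$

Let $\mathcal S$ consist of the restrictions to $[0,\infty)$ of real $C^\infty$ functions on $\mathbb R$ that vanish at 0 and are constant for large arguments. For $f\in\mathcal S$, the function $\{f(\infty)-f(u)\}e^u$ on $[0,\infty)$ extends to a smooth compactly supported function on $\mathbb R$. By Fourier inversion, there is a Schwartz function $\psi$ with

$$f(\infty)-f(u)=\int e^{-(1+\mathrm it)u}\psi(t)\,dt,\qquad u\ge0.$$

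Subtracting this identity from its value at $u=0$ gives $f(u)=\int e_{1+\mathrm it}(u)\psi(t)\,dt$. Integrating (6.5), we obtain

$$\gamma\{\zeta(\mu)\mu[f]:\mu\in\mathcal M\}\le CD\int(1+t^2)|\psi(t)|\,dt=:C_fD.\tag{6.6}$$

*Step 4: the corner of $T$.* We fix three members of $\mathcal S$, so their constants in (6.6) are absolute.

- Choose $\theta\in\mathcal S$ with $T\le\theta\le4T$ and $\theta=1$ on $[1/2,\infty)$.
- Put $b(u)=(u-1)\chi(u)$, where $\chi$ is smooth, takes values in $[0,1]$, is supported in $[1/2,2]$ and equals 1 near $u=1$.
- Put $f_0=T+b_+$. Since $f_0(u)=u$ near $u=1$, we have $f_0\in\mathcal S$.

For an integer-valued measure $\Pi\in\mathcal M$, write $R=\Pi[\theta]$, $B=\Pi[b]$ and $\zeta=\zeta(\Pi)$. Define

$$G(\Pi)=\Pi[b_+]\,(2-R)_+,\qquad H(\Pi)=(1-R)_+.$$

Suppose that $R_i<2$. Then $\zeta_i=1$, because $e_1\le T\le\theta$. Moreover, at most one point of $\Pi$, counted with multiplicity, has $u_i\ge1/2$. It follows that $\Pi[b_+]_i=(B_i)_+\le1$. If instead $R_i\ge2$, then $G_i=H_i=0$. In both cases,

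$$G=\min\{(\zeta B)_+,1\}\,(2\zeta-\zeta R)_+,\qquad H=(\zeta-\zeta R)_+.$$

These are Lipschitz functions of $(\zeta,\zeta B,\zeta R)$ on the values attained. By (6.4) and (6.6), the classes $\{G(\Pi)\}$ and $\{H(\Pi)\}$ have width at most $CD$. By (G1), so do the classes of their expectations.

Now restrict to measures $\mu$ with $\mu[T]\le1/8$ in every coordinate, and let $\Pi$ be Poisson with intensity $\mu$. Then

$$1\ge EH_i\ge1-\mu[\theta]_i\ge1/2.$$

A Poisson variable $X$ with mean $\nu$ satisfies $E\{Xf(X)\}=\nu Ef(X+1)$. Applying this identity at each atom gives

$$EG_i=\int b_+(u_i)\,E\{2-R_i-\theta(u_i)\}_+\,\mu(d\mathbf u)=\mu[b_+]_i\,EH_i,$$

because $\theta=1$ on the support of $b$. Hence $\mu[b_+]=EG/EH$. Division is Lipschitz on $[0,2]\times[1/2,1]$, so these vectors $\mu[b_+]$ form a class of width at most $CD$.

For the same measures we have $\zeta(\mu)=1$, and (6.6) bounds the width of the vectors $\mu[f_0]$ by $CD$. Finally, $\mu[T]=\mu[f_0]-\mu[b_+]$. Thus $\gamma(\mathcal Y/8)\le CD$, as required. $\square$

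6.4. *Proof of Theorem 3.* Write $F_{\mathbf w}=L_{\mathbf w}(T,\cdot)$ and $F_0=F_{\mathbf w^{(0)}}$. Put $C_2=10^4C_0^2$ and $N_*=C_2N(d,W,\varepsilon)$.

Suppose that the current weights $\mathbf w$ have size $M>N_*$ and satisfy $|F_{\mathbf w}-F_0|\le\varepsilon F_0$. Then $F_{\mathbf w}\le2F_0$. Taking $\mathbf A$ to be a large multiple of the identity gives $\sum_iw_i\le2W$. Set

$$\Lambda=\log_2(32W/M),\qquad\delta=2C_0\sqrt{d\Lambda/M}.$$

For $j\in\mathbb Z$, let $I_j=\{i:2^j\le w_i<2^{j+1}\}$ and $\delta_j=\delta\max(1,2^{-j})$. Call $I_j$ large if $|I_j|\ge C_0^2d/\delta_j^2$. In each large group, perform the step (2.2) with tolerance $\delta_j$. By Theorem 1, we may choose $\boldsymbol\sigma$ so that at least half of the group is deleted. Leave the other groups unchanged.

*Size.* Groups with $2^j\ge8W/M$ contain at most $M/4$ observations in total. The remaining groups that are not large contain at most

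$$\frac{C_0^2d}{\delta^2}\Big(\log_2\frac{8W}M+1+\sum_{j<0}4^j\Big)\le\frac{C_0^2d\Lambda}{\delta^2}=\frac M4.$$

So the large groups contain at least $M/2$ observations, and the new size is at most $3M/4$.

*Error.* The groups with $j\ge0$ change $F_{\mathbf w}$ by at most $\delta F_{\mathbf w}\le2\delta F_0$. For $j<0$ and $i\in I_j$, we have $\delta_jw_i\le2\delta\le2\delta w_i^{(0)}$. These groups therefore change it by at most a further $2\delta F_0$.

Since $M>N_*\ge32d/\varepsilon^2$, we have $\Lambda\le2\log(2+W\varepsilon^2/d)$. Consequently,

$$4\delta\le\frac{8\sqrt2\,C_0}{\sqrt{C_2}}\,\varepsilon\sqrt{N_*/M}\le\frac\varepsilon8\sqrt{N_*/M}.$$

Over any sequence of such rounds, the values of $M$ exceed $N_*$ and each is at most $3/4$ of the previous one. Hence

$$\sum\sqrt{N_*/M}\le\sum_{l\ge0}(3/4)^{l/2}<8.$$

By induction, the accumulated error never exceeds $\varepsilon F_0$, and the rounds continue until the size is at most $N_*$. Proposition 1 extends the guarantee to all of $\Phi$. $\square$

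6.5. *Proof of Theorem 4.* We place a cut problem at each of many scales. At a single scale, the order $d/\varepsilon^2$ is the known lower bound for cut sparsifiers (Andoni, Krauthgamer and Woodruff [1]). Examples with many scales were used in [14] to bound total sensitivity from below.

Normalize $\rho(1)=1$, and put $p=(a+b)/2$ and $\kappa=(a-b)/2$. Choose an integer $L\ge2$, depending only on $\rho$, so large that $R=L^{1/p}$ satisfies $2K\sum_{l\ge1}R^{-\kappa l}\le1/2$. By (A), the numbers $\pi_l=L^{-l}\rho(R^l)$, $l\in\mathbb Z$, satisfy $\pi_l\le KR^{-\kappa|l|}$. Thus

$$\pi_0=1,\qquad\sum_{l\ne0}\pi_l\le1/2.\tag{6.7}$$

Let $q=\lfloor1/(300\varepsilon^2)\rfloor$. The assumptions give $q\ge1/(600\varepsilon^2)$ and $2q\le d$. Take $B=\lfloor d/(2q)\rfloor\ge d/(4q)$ disjoint blocks of coordinates, each with basis vectors $\mathbf e_1,\dots,\mathbf e_q,\mathbf e'_1,\dots,\mathbf e'_q$. In each block, include $L^k$ copies of

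$$R^{-k}(\mathbf e_u-\mathbf e'_v),\qquad1\le u,v\le q,\quad0\le k<J.$$

Here $J$ is the largest integer for which the total number of observations is at most $n$. Pad with zero vectors.

Since $Bq^2\le d/\varepsilon^2\le n$, we have $J\ge1$. Maximality gives $L^{J+1}>n\varepsilon^2/d$. It follows that $2+n\varepsilon^2/d\le L^{4J}$, that is,

$$J\ge\frac{\log(2+n\varepsilon^2/d)}{4\log L}.\tag{6.8}$$

Let $\mathbf w$ satisfy (3.1), and fix a block. Write the total weight on the copies indexed by $(u,v,k)$ as $L^k(1+D^{(k)}_{uv})$. For $\boldsymbol\eta,\boldsymbol\xi\in\{-1,1\}^q$, put

$$\Delta_k(\boldsymbol\eta,\boldsymbol\xi)=\sum_{u,v}D^{(k)}_{uv}\,\frac{1-\eta_u\xi_v}2.$$

Apply (3.1) with $\boldsymbol\beta=R^j(\boldsymbol\eta,\boldsymbol\xi)/2$ on this block and zero elsewhere. Dividing by $L^j$ and using (6.7) gives

$$\Big|\sum_{k<J}\pi_{j-k}\Delta_k\Big|\le\tfrac32\varepsilon q^2.$$

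Choose $j$ to maximize $|\Delta_j|$. By (6.7), the left side is at least $|\Delta_j|/2$. So $|\Delta_k|\le3\varepsilon q^2$ for all $k$ and all signs, and

$$|\boldsymbol\eta^{\mathsf T}\mathbf D^{(k)}\boldsymbol\xi|=|\Delta_k(-\boldsymbol\eta,\boldsymbol\xi)-\Delta_k(\boldsymbol\eta,\boldsymbol\xi)|\le6\varepsilon q^2.\tag{6.9}$$

Suppose that at some level $k$ at least half of the pairs $(u,v)$ have total weight zero. Let $z_u$ be the number of such pairs in row $u$. The corresponding entries of $\mathbf D^{(k)}$ equal $-1$. Khintchine's inequality $E|\sum_vc_v\xi_v|\ge\|\mathbf c\|_2/\sqrt2$ gives

$$\max_{\boldsymbol\eta,\boldsymbol\xi}\boldsymbol\eta^{\mathsf T}\mathbf D^{(k)}\boldsymbol\xi\ge\sum_u\sqrt{z_u/2}\ge\sum_u\frac{z_u}{\sqrt{2q}}\ge\frac{q^{3/2}}{2\sqrt2}.$$

Together with (6.9), this forces $q\varepsilon^2\ge1/288$, contrary to the choice of $q$.

Every level of every block therefore retains at least $q^2/2$ observations. The size of $\mathbf w$ is at least $BJq^2/2\ge dJ/(4800\varepsilon^2)$, and (6.8) proves the theorem. $\square$

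6.6. *Proof of Theorem 5.* We first recall how to find a spanner. If there are at most $3d$ vectors, keep them all. Otherwise work in their span, choose a spanning sublist $\mathcal R$ of size $3d$, and put $\mathbf G=\sum_{i\in\mathcal R}\mathbf x_i\mathbf x_i^{\mathsf T}$.

If a vector $\mathbf x$ outside $\mathcal R$ has $\mathbf x^{\mathsf T}\mathbf G^{-1}\mathbf x>1$, add it, and then delete a member of smallest leverage. That leverage is less than $1/3$, so the exchange multiplies $\det\mathbf G$ by more than $4/3$. For rational data, the search stops after polynomially many exchanges. The result is a spanner, since $\mathbf x^{\mathsf T}\mathbf G^{-1}\mathbf x$ is the least squared norm of a coefficient vector representing $\mathbf x$.

*One group.* Consider a selected group of size $m$, where $6d\le m\le M$. Let $\mathcal R_1,\dots,\mathcal R_r$ be its spanners, so that $r\ge m/(12d)$ and $|U|\ge m/2$. Put

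$$h_i(\boldsymbol\beta)=\min(|\mathbf x_i^{\mathsf T}\boldsymbol\beta|,1),\qquad F(\boldsymbol\beta)=\sum_ih_i(\boldsymbol\beta)^2,$$

where the sum is over the group. We claim that, with probability at least $1-M^{-3}$,

$$\Big|\sum_{i\in U}\xi_ih_i(\boldsymbol\beta)^2\Big|\le C\sqrt{\frac{\log^3M}r}\,F(\boldsymbol\beta)\qquad\text{for all }\boldsymbol\beta.\tag{6.10}$$

Reversing all signs does not affect this event.

For $k\in\{1,2,4,\dots\}$ with $k\le2m$, let $\mathcal H_k=\{(h_i(\boldsymbol\beta))_{i\in U}:F(\boldsymbol\beta)\le kr\}$. If $F(\boldsymbol\beta)\le kr$, then some $\mathcal R_l$ contributes at most $k$ to $F(\boldsymbol\beta)$. Its residual vector can be written as $\mathbf v+\mathbf v'$, where $\mathbf v$ has at most $k$ nonzero entries and $\|\mathbf v'\|_2^2\le k$. By the spanner property, there are fixed vectors $\mathbf c_{il}$ such that

$$\mathbf x_i^{\mathsf T}\boldsymbol\beta=\langle\mathbf c_{il},\mathbf v+\mathbf v'\rangle,\qquad\|\mathbf c_{il}\|_2\le1,\quad i\in U.$$

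Fix $0<\tau\le1$. The dual Sudakov inequality ([13], Section 3.3) covers the Euclidean unit ball by $\exp\{C(E\|\mathbf g\|)^2/\tau^2\}$ balls of radius $\tau$ in any seminorm $\|\cdot\|$. Apply it to $\max_i|\langle\mathbf c_{il},\cdot\rangle|$ and rescale. Then $\mathbf v'$ is within $\tau$ of one of $\exp(Ck\tau^{-2}\log M)$ centers $\mathbf v_0'$.

There are at most $M(M+1)^k$ choices of $l$ and of the support of $\mathbf v$. Given these and the center, record the signs of

$$\langle\mathbf c_{il},\mathbf v+\mathbf v_0'\rangle-j\tau,\qquad i\in U,\quad j\in\mathbb Z,\quad|j|\le\lceil1/\tau\rceil.$$

These are $Q\le5M/\tau$ affine functions of at most $k$ variables, so they have at most $(2Q+1)^k$ sign patterns. Each pattern confines $\min(|\langle\mathbf c_{il},\mathbf v+\mathbf v_0'\rangle|,1)$ to an interval of length $\tau$. Hence $\mathcal H_k$ contains a $3\tau$-net in the maximum norm with at most $\exp(Ck\tau^{-2}\log M)$ points.

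We chain these nets as in Rudelson and Vershynin [17], using $\tau=2^{-j}$ for $0\le j\le\lceil\log_2M\rceil$. For $\mathbf h,\mathbf h'\in\mathcal H_k$,

$$\|\mathbf h^2-\mathbf h'^2\|_2\le2\sqrt{kr}\,\|\mathbf h-\mathbf h'\|_\infty.$$

At scale $\tau$, the increments of the squared vectors thus have Euclidean norm at most $C\tau\sqrt{kr}$. This includes the initial increment from zero. There are at most $\exp(Ck\tau^{-2}\log M)$ of them. By Hoeffding's inequality, with probability at least $1-M^{-6}$ all their signed sums are at most $Ck\sqrt{r\log M}$ in absolute value. The remainder after the last scale is at most 6.

Sum over the scales, and take a union bound over $j$ and $k$. With probability at least $1-M^{-3}$,

$$\sup_{\mathbf h\in\mathcal H_k}\Big|\sum_{i\in U}\xi_ih_i^2\Big|\le Ck\sqrt r\log^{3/2}M\qquad\text{for all these }k.\tag{6.11}$$

If $F(\boldsymbol\beta)\ge r$, choosing $k$ with $F(\boldsymbol\beta)\le kr\le2F(\boldsymbol\beta)$ gives (6.10).

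If $0<F(\boldsymbol\beta)<r$, some spanner contributes at most $F(\boldsymbol\beta)/r<1$, so none of its residuals is truncated. Therefore $(\mathbf x_i^{\mathsf T}\boldsymbol\beta)^2\le F(\boldsymbol\beta)/r$ on $U$. With $t^2=r/F(\boldsymbol\beta)$, we have $F(t\boldsymbol\beta)\le r$ and $h_i(t\boldsymbol\beta)^2=t^2h_i(\boldsymbol\beta)^2$ on $U$. Now (6.11) with $k=1$ gives (6.10). The case $F(\boldsymbol\beta)=0$ is trivial.

*All rounds.* Put $N_*=C_3N\log^3(2+N)$ and $\Lambda=\log_2(32n/M)$. For large $C_3$ and $M>N_*$, we have $d\Lambda\le2\varepsilon^2N$, and every selected group has at least $6d$ members.

As long as the accumulated relative error for the loss $\min(t^2,1)$ is at most 1, the total weight is at most $2n$. To see this, take a large $\boldsymbol\beta$ orthogonal to no observation. Then weights of at least $8n/M$ belong to at most $M/4$ observations. There are at most $\Lambda$ other groups, and the unselected ones among them hold at most $M/4$ observations. The selected groups thus hold at least $M/2$, and the round deletes at least $M/8$.

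By (6.10), the round adds relative error at most $C\varepsilon(N\log^3M/M)^{1/2}$. Since $M$ decreases geometrically, these errors sum to at most $C\varepsilon(N\log^3N_*/N_*)^{1/2}$. This is at most $\varepsilon$ for large $C_3$. By induction, the algorithm succeeds whenever all the events (6.10) hold. The probability that one fails is at most $\sum_{M>N_*}M\cdot M^{-3}\le0.01$.

Every completed round deletes an observation, so there are at most $n$ rounds, each taking polynomial time. Proposition 1 extends the guarantee to all $\varphi\in\Phi$. $\square$

**7. Discussion.** Applied to the weights of the observations, one LLA step halves a comparably weighted data set at relative error of order $\sqrt{d/m}$. Repeating it gives universal sparsifiers of size $O(d\varepsilon^{-2}\log(2+n\varepsilon^2/d))$. In the range of Theorem 4, this order is optimal for each of the standard robust losses.

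Several questions remain open. We do not know whether the optimal size is attainable in polynomial time, and Algorithm 1 is not claimed to match the running time of [11]. For $\varepsilon$ well below $d^{-1/2}$, the optimal size may depend on the smoothness of the loss. Finally, our terms share one function $\varphi$, up to weights and rescaling of the observations, whereas [11] permits a different loss for each term. The optimal size in that generality is unknown to us.

## REFERENCES

[1] Andoni, A., Krauthgamer, R. and Woodruff, D. P. (2014). The sketching complexity of graph cuts. arXiv:1403.7058.

[2] Basu, A., Kothari, P. K., Meka, R. and Tudose, S. (2026). Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261.

[3] Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. *SIAM J. Comput.* **41** 1704–1721.

[4] Bhaskara, A., Mahabadi, S. and Vakilian, A. (2023). Tight bounds for volumetric spanners and applications. In *Advances in Neural Information Processing Systems* **36**.

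[5] Brakensiek, J. and Guruswami, V. (2025). Redundancy is all you need. In *Proc. 57th ACM Symposium on Theory of Computing* 1614–1625.

[6] Candès, E. J., Wakin, M. B. and Boyd, S. P. (2008). Enhancing sparsity by reweighted $\ell_1$ minimization. *J. Fourier Anal. Appl.* **14** 877–905.

[7] Clarkson, K. L., Wang, R. and Woodruff, D. P. (2019). Dimensionality reduction for Tukey regression. In *Proc. 36th International Conference on Machine Learning*.

[8] Dai, F. and Kosov, E. (2026). Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$. arXiv:2612.02223.

[9] Eldan, R. and Singh, M. (2018). Efficient algorithms for discrepancy minimization in convex sets. *Random Structures Algorithms* **53** 289–307.

[10] Goel, A. and Estrin, D. (2005). Simultaneous optimization for concave costs: Single sink aggregation or single source buy-at-bulk. *Algorithmica* **43** 5–15.

[11] Jambulapati, A., Lee, J. R., Liu, Y. P. and Sidford, A. (2024). Sparsifying generalized linear models. In *Proc. 56th ACM Symposium on Theory of Computing*. arXiv:2311.18145.

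[12] Koutis, I. and Xu, S. C. (2016). Simple parallel and distributed algorithms for spectral graph sparsification. *ACM Trans. Parallel Comput.* **3**.

[13] Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer, Berlin.

[14] Musco, C., Musco, C., Woodruff, D. P. and Yasuda, T. (2022). Active linear regression for $\ell_p$ norms and beyond. In *Proc. 63rd IEEE Symposium on Foundations of Computer Science*.

[15] Pisier, G. (1989). *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge Univ. Press.

[16] Reis, V. and Rothvoss, T. (2026). Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147.

[17] Rudelson, M. and Vershynin, R. (2008). On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.* **61** 1025–1045.

[18] Talagrand, M. (1990). Embedding subspaces of $L_1$ into $\ell_1^N$. *Proc. Amer. Math. Soc.* **108** 363–369.

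[19] Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge Univ. Press.

[20] Zou, H. and Li, R. (2008). One-step sparse estimates in nonconcave penalized likelihood models. *Ann. Statist.* **36** 1509–1533.

[21] Linear-size simultaneous equal-weight sampling discretization in $L_p$ for $0<p\le2$ (2026). Preprint, arXiv:2612.13781.
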